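\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\ord}{ord}

\title{Quantum cluster algebras of tame type and the dual canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Weyl group element $w=s_1s_2s_1s_2$ of type $A_1^{(1)}$, Lampe found the quantum cluster variables and a sequence of Chebyshev polynomials of the second kind in the dual canonical basis of $U_q^+(w)$. We determine exactly how far this picture extends.

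Let $w$ be any Weyl group element of any symmetrizable Kac-Moody algebra. If the cluster structure of $U_q^+(w)$ is tame, then every dual canonical basis element is a quantum cluster monomial times a product of Chebyshev polynomials in commuting basis elements. This covers the whole of $U_q(\mathfrak n)$ in types $A_5$, $B_3$, $C_3$, $D_4$ and $G_2$. If the cluster structure is not tame, then the basis elements along some ray satisfy no linear recursion at $q=1$, even with polynomial coefficients. The same dichotomy holds for the common triangular bases of skew-symmetrizable quantum cluster algebras.
\end{abstract}

\section{Introduction}
Let $\mathfrak g$ be a symmetrizable Kac-Moody algebra and let $w$ be a Weyl group element of length $\ell$. The subalgebra $U_q^+(w)\subseteq U_q(\mathfrak n)$ has a {\it dual canonical basis} $\{B[\mathbf a]\colon \mathbf a\in\N^\ell\}$. One purpose of cluster theory is to describe this basis in multiplicative terms.

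Lampe (\cite{La}) treated $w=s_1s_2s_1s_2$ in type $A_1^{(1)}$. His result has two parts. First, $U_q^+(w)$ is a quantum cluster algebra of Kronecker type whose cluster variables are dual canonical. Second, the elements $B[n,0,0,n]$ are, up to frozen factors, the values $S_n(\zeta)$ at a single element $\zeta$ of the {\it Chebyshev polynomials}
\[S_0=1,\qquad S_1=x,\qquad S_{n+1}=xS_n-S_{n-1}.\]
These elements and the cluster monomials exhaust the basis, see \cite[Proposition 6.1]{BZ2}.

The first part is now known for all $\mathfrak g$ and $w$. The cluster structure is due to Gei\ss-Leclerc-Schr\"oer (\cite{GLS2}) and Goodearl-Yakimov (\cite{GY}). Cluster monomials are dual canonical by Kang-Kashiwara-Kim-Oh (\cite{KKKO}) in symmetric type, and by Qin (\cite{Q2}) in general. Qin identifies the dual canonical basis with the {\it common triangular basis} of \cite{Q1}.

Much less is known about the second part, which concerns the basis elements that are not cluster monomials. Leclerc (\cite{Le}) found such elements in types $A_5$, $B_3$, $C_3$, $D_4$ and $G_2$. Arkani-Hamed, Lam and Spradlin (\cite{ALS}) observed the beginning of a Chebyshev recursion in a Grassmannian, and asked when the generating series of basis elements along a ray is rational. The closest earlier result is that of Qin and Shen (\cite{QS}). They prove Thurston's conjecture that for an unpunctured surface the common triangular basis is the band basis, which is built from the polynomials $S_n$.

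Our aim is to settle the second part for all $\mathfrak g$ and $w$. Call a cluster algebra {\it tame} if $|b_{ij}b_{ji}|\le 4$ for all mutable indices $i,j$ in all seeds. The main results are as follows. Theorem \ref{thm:tame} says that in the tame case every basis element has the form
\[X^m\,S_{n_1}(\zeta_1)\cdots S_{n_r}(\zeta_r),\]
where $X^m$ is a cluster monomial and the $\zeta_i$ are commuting basis elements. It also says that this product is a basis element for every choice of the $n_i$. Theorem \ref{thm:wild} says that in every other case there is a ray along which no linear recursion exists. Both theorems hold for every quantum cluster algebra with a common triangular basis, in the setting of Subsection \ref{setup}. Within that setting the tame case includes punctured surfaces, orbifolds and the exceptional mutation classes. The results are combined in Theorem \ref{thm:main}.

Positivity is not available for non-symmetric $\mathfrak g$, and we do not use it. The Chebyshev recursion comes instead from a bilinear form for which the basis is almost orthonormal (Section \ref{sec:form}). The form is modelled on the infrared formula for Schur indices of C\'ordova-Gaiotto-Shao (\cite{CGS}, see also \cite{AG}). In Section \ref{sec:rec} we combine it with Dehn twists, which were used to study degrees and bases by Yurikusa (\cite{Y}) and Mandel-Qin (\cite{MQ}). Section \ref{sec:frames} constructs the twists, using the classification of Felikson-Shapiro-Tumarkin (\cite{FST1,FST2}).

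\section{The triangular basis of a quantum cluster algebra}
\subsection{Seeds and the dual canonical basis}\label{setup}
Let $\A$ be a quantum cluster algebra (\cite{BZ1}) over $\Z[v^{\pm1}]$ with inverted frozen variables. A seed has an index set $I$, a set $I_0\subseteq I$ of mutable indices, an $I\times I_0$ matrix $\tB=(b_{ij})$ with principal part $B$, and a quantum torus with basis $X^m$, $m\in\Z^I$. Our conventions are
\[X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'},\qquad \Lambda(m,\tB e)=\langle m,e\rangle:=\sum_{k\in I_0}d_km_ke_k,\]
with positive integers $d_k$. Unit vectors are denoted by $\ep_k$, and $Y^e=X^{\tB e}$. The bar involution is the anti-automorphism that fixes every $X^m$ and inverts $v$. Let $\iota$ be the automorphism $X^m\mapsto X^{-m}$.

Throughout we assume that $\A$ has a reddening sequence, equals its upper cluster algebra, and has a common triangular basis. Put
\[\Psi_d(y)=\prod_{j\ge0}\bigl(1+v^{d(2j+1)}y\bigr)^{-1}=1+\frac{y}{v^d-v^{-d}}+\cdots.\]
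Suppose that a reddening sequence mutates at $k_1,k_2,\ldots$, with $c$-vectors $\sigma_1c_1,\sigma_2c_2,\ldots$, where $c_j\ge0$ and $\sigma_j=\pm1$. The {\it Donaldson-Thomas series} (\cite{K}) is
\[\E=\sum_{e\ge0}\E_eY^e=\Psi_{d_{k_1}}(Y^{c_1})^{\sigma_1}\Psi_{d_{k_2}}(Y^{c_2})^{\sigma_2}\cdots.\]
We use the following known facts. For (B1)--(B3) see \cite{Q1,Q2,Q3} and \cite{K}; for (B4) see \cite[Section 3]{Q4}.

\begin{itemize}
\item[(B1)] The basis contains all cluster monomials. In every seed it is indexed by {\it degrees} $g\in\Z^I$, and
\[L_g=\overline{L_g}=\sum_{0\le e\le f(g)}c_{g,e}X^{g+\tB e},\qquad c_{g,0}=c_{g,f(g)}=1.\]
The $c_{g,e}$ depend only on $B$, the $d_k$ and the mutable part of $g$. Mutation at $k$ changes the degree by
\begin{equation}\label{trop}
g_k'=-g_k,\qquad g_j'=g_j+[b_{jk}]_+[g_k]_+-[-b_{jk}]_+[-g_k]_+\quad(j\neq k).
\end{equation}
\item[(B2)] If the mutable part of $a$ is non-negative, then
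\[v^{-\Lambda(a,g)}X^aL_g\in L_{a+g}+\sum_{e\ge0,\ e\ne0}v\Z[v]L_{a+g+\tB e}.\]
\item[(B3)] The {\it twist} $D(x)=\E\,\iota(x)\,\E^{-1}$ is an automorphism of $\A$ that does not depend on the seed and permutes the basis. Thus $D(L_g)=L_{\tau g}$ with $\tau g=-g-\tB f(g)$. The map $\tau$ is a composition of maps (\ref{trop}) and a linear map.
\item[(B4)] Let $J\subseteq I_0$ and freeze the other indices. The new principal part $B_J$ has a reddening sequence, and the new upper cluster algebra has a common triangular basis. Its element $L_g^J$ is obtained from $L_g$ by deleting the terms for which $e$ is not supported on $J$.
\end{itemize}
These facts also hold for the upper cluster algebras in (B4). So do all statements of Sections 2 and 3, except that Proposition \ref{adj} is only claimed for $\A$.

By \cite{GY} and \cite[Theorem 9.5.1]{Q2}, the localization of the integral form of $U_q^+(w)$ at the frozen variables satisfies our assumptions. Up to powers of $q^{1/2}$ and frozen factors, the $L_g$ are the $B[\mathbf a]$. The degree in the initial seed is linear in $\mathbf a$.

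As in \cite{La}, square roots of frozen variables are convenient. We adjoin them, together with $v^{1/4}$, and allow half-integral frozen coordinates in degrees. This affects none of the facts above.

\subsection{Freezing and coherent degrees}
Let $t'$ be the mutation of a seed $t$ at $k$. Identify their tori by $\ep_k'=-\ep_k+\sum_j[-b_{jk}]_+\ep_j$ and $\ep_j'=\ep_j$ for $j\ne k$. Then $Y'^{\ep_k}=Y^{-\ep_k}$, and expansions and degrees change by
\begin{equation}\label{mut}
x'=\Psi^{-1}x\Psi,\qquad g'=g+[g_k]_+\tB\ep_k,\qquad\text{where }\Psi=\Psi_{d_k}(Y^{\ep_k}).
\end{equation}
Conjugation by $\Psi$ acts separately on each {\it line} $m+\Z\tB\ep_k$. In particular $f_k(g)=0$ implies $g_k\ge0$, since otherwise $\Psi^{-1}X^g\Psi$ is not a Laurent polynomial.

\begin{lemma}\label{box}
\begin{itemize}
\item[(a)] If $x\in\A$ is supported on $\{g+\tB e\colon 0\le e\le e^*\}$, then so is every basis element that occurs in $x$.
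\item[(b)] If $L_g^J$ contains no negative power of any $X_k$ with $k\in I_0\setminus J$, then $L_g^J=L_g$.
\item[(c)] The series $\E^J$ of $B_J$ is the part of $\E$ supported on $J$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Distinct basis elements have distinct first exponents $g'$ and distinct last exponents $-\tau g'$. Order exponents by $m\le m+\tB e$ for $e\ge0$. In a finite sum of basis elements, a minimal first exponent cannot cancel, and neither can a maximal last exponent.

(b) The element $L_g^J$ is Laurent in the given seed and in all adjacent seeds, so it lies in $\A$ by \cite{BZ1}. By (a) every $L_{g'}$ occurring in it equals $L_{g'}^J$. These elements are linearly independent, so only $L_g$ occurs.

(c) By (B3) and (B4) both series conjugate $X_j^{-1}$ to $L^J_{-\ep_j}$ for all $j\in J$. This determines a series with constant term $1$.
\end{proof}

Let $V=\R^{I_0}$ be the space of mutable parts of degrees. We identify the spaces $V$ of different seeds by (\ref{trop}). By (B3), $\tau$ and $f$ are continuous piecewise linear maps on $V$. Call two vectors {\it coherent} if in no seed they have a coordinate of opposite signs. Mutations, $\tau$ and $f$ are additive on pairwise coherent vectors. The degrees of the variables of one cluster are coherent, and they span a {\it cluster cone}.

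For a mutable cluster variable $\gamma=X_k$ put $Z_\gamma=\{g\in V\colon f_k(g)=0\}$. A lattice point $g$ lies in $Z_\gamma$ if and only if $L_g$ quasi-commutes with $\gamma$. So $Z_\gamma$ depends only on $\gamma$. We call $g$ {\it filling} if it lies in no $Z_\gamma$.

\begin{lemma}\label{cone}
In a seed containing $\gamma=X_k$, the set $Z_\gamma$ is a closed convex cone with $\ep_k$ in its interior. It contains every vector coherent with $\ep_k$. If the cluster cones of $B_{I_0\setminus\{k\}}$ are dense, then cluster cones are dense in $Z_\gamma$.
\end{lemma}
\begin{proof}
Convexity follows by applying Lemma \ref{box}(a) to $L_gL_{g'}$. By Lemma \ref{box}(b), every lattice point $g$ has $g+N\ep_k\in Z_\gamma$ for large $N$. Hence $\ep_k$ is interior. If $g$ is coherent with $\ep_k$, then $f(g)=f(g+N\ep_k)$, so $g\in Z_\gamma$. Finally, suppose that $g\in Z_\gamma$ and that mutations away from $k$ make all other coordinates of $g$ non-negative. Then $g_k\ge0$ as well, so $g$ lies in a cluster cone.
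\end{proof}

Let $h\in V$ be a lattice point fixed by $\tau$, and put $\delta=f(h)$. We always lift $h$ to the degree $-\frac12\tB\delta$. Then $D(L_h)=L_h$, and both $X^h$ and $X^{-h}$ occur in $L_h$. Define
\[\phi_h(g)=\max\{\Lambda(g,m)\colon X^m\text{ occurs in }L_h\}.\]
This is a convex function on $V$ with $\phi_h(g)\ge|\Lambda(g,h)|$. It is a case of Cao's tropical invariant (\cite{C}).

\begin{lemma}\label{phi}
The function $\phi_h$ does not depend on the seed. If $\phi_h(g)=0$, then $\Lambda(g,h)=0$ in all seeds, and $g$ and $h$ are coherent.
\end{lemma}
\begin{proof}
After exchanging $t$ and $t'$ we may assume $g_k\le0$. On each line the maximum is then attained at the lowest power of $Y^{\ep_k}$. This term and $g$ are unchanged by (\ref{mut}), which proves the first claim. If $g_kh_k<0$, then (\ref{mut}) changes $\Lambda(g,h)$ by $\pm d_kg_kh_k\neq0$. This gives the last claim.
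\end{proof}

\section{An invariant bilinear form}\label{sec:form}
\subsection{Almost orthonormality}
We expand rational functions of $v$ at $v=0$. Write $\ord$ for the order of vanishing and $\mm$ for the set of series of positive order. A bar-invariant Laurent polynomial in $\mm$ is zero.

\begin{prop}\label{orth}
We have $L_g\E=X^g+\sum_{e\ne0}a_{g,e}X^{g+\tB e}$ with $a_{g,e}\in\mm$. Moreover, $\ord a_{g,e}\to\infty$ as $|e|\to\infty$.
\end{prop}
\begin{proof}
Let $b\in\N^{I_0}$ have large entries. By (B3) we have $\E X^{-b}\E^{-1}=L_{-b}$. Hence $P_{g,b}=v^{\Lambda(g,b)}X^{g+b}L_{-b}$ satisfies
\begin{equation}\label{P}
P_{g,b}\,\E=\sum_ev^{\langle g+2b,e\rangle}\E_eX^{g+\tB e},\qquad L_g\in P_{g,b}+\sum_{e\ne0}v\Z[v]L_{g+\tB e}.
\end{equation}
The second formula is (B2), and its sum is finite. Given $e\ne0$, choose $b$ so large that $v^{\langle g+2b,e\rangle}\E_e\in\mm$. Then $a_{g,e}\in\mm$ follows by induction on $|e|$, for all $g$ at once.

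For $g=0$ this gives $\ord\E_e\ge0$. So the coefficients of $P_{g,b}\E$ tend to zero. Iterating (\ref{P}) $N$ times writes $L_g$ as a finite combination of elements $P_{g',b'}$ plus an element of $\sum v^N\Z[v]L_{g'}$. The second claim follows.
\end{proof}

Let $(x\E)_m$ be the coefficient of $X^m$ in $x\E$. By Proposition \ref{orth} the sum
\[(x,y)=\sum_m(x\E)_m(y\E)_m\qquad(x,y\in\A)\]
converges. It defines a symmetric bilinear form with
\begin{equation}\label{on}
(L_g,L_{g'})\in\delta_{g,g'}+\mm.
\end{equation}

\subsection{The adjoint of multiplication}
\begin{prop}\label{adj}
The form does not depend on the seed, and $(ax,y)=(x,yD(a))$ for all $a,x,y\in\A$.
\end{prop}
\begin{proof}
In the basis $\{X^m\}$, left multiplication by a monomial $a$ is the transpose of right multiplication by $\iota(a)$. Since $\E\iota(a)=D(a)\E$, the formula holds for the cluster monomials $a$ of the given seed. The elements $a$ for which it holds form a subalgebra. So it suffices to prove that adjacent seeds $t,t'$ define the same form.

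Use (\ref{mut}), and let $\E'$ be the series of $t'$. Put $F=\Psi^{-1}\E$ and $F'=\E'\iota(\Psi)^{-1}$. By Lemma \ref{box}(c) both equal $1$ on the line through the origin. By (B3) both solve the equations
\[X_jF=F\,\iota(D^{-1}X_j)\qquad(j\in I_0\setminus\{k\}),\]
where $D^{-1}X_j$ is expanded in $t$. The Laurent polynomial $\iota(D^{-1}X_j)=\E^{-1}X_j\E$ is $X_j$ plus multiples of monomials $X_jY^e$ with $e_j>0$. So the equations determine the solution line by line, and give it finite support on every line. Thus $F=F'$, and
\[x\E=\Psi R,\qquad x'\E'=R\,\iota(\Psi),\qquad\text{where }R=x'F.\]

Fix a line $m+\Z\tB\ep_k$ and put $s=m_k$, $d=d_k$. Encode $\sum_jr_jX^{m+j\tB\ep_k}$ as $\sum_jr_jz^j$. The pairing of two series $A_1,A_2$ on the line is the constant term of $A_1(z)A_2(z^{-1})$. Put $\psi_s(z)=\Psi_d(v^{ds}z)$. If $R$ is encoded by the Laurent polynomial $r(z)$, then $x\E$ and $x'\E'$ are encoded by
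\[\psi_{-s}(z)r(z)\qquad\text{and}\qquad\psi_{-s}(z^{-1})r(z).\]
For $s\le0$ the coefficients of $\psi_{-s}$ tend to zero. So the line contributes the same constant term to both forms.

For $s>0$ we have $\psi_{-s}=\psi_s/\pi$, where
\[\pi(z)=\prod_{j=0}^{s-1}\bigl(1+v^{d(2j+1-s)}z\bigr)=z^s\pi(z^{-1}).\]
Proposition \ref{orth} for $t$ shows that $r/\pi$ has no pole with $0<|z|\le1$ in the $v$-adic absolute value. For $t'$ it shows that there is no finite pole with $|z|\ge1$. Hence $r=\pi r_0$ with a Laurent polynomial $r_0$. The two series are now $\psi_s(z)r_0(z)$ and $z^s\psi_s(z^{-1})r_0(z)$, and again the contributions agree.
\end{proof}

\section{A Chebyshev recursion for basis elements}\label{sec:rec}
\subsection{Frames}
We identify subsets of $I_0$ with their indicator vectors. A {\it gauge} on $S_0\subseteq I_0$ is a function $\nu\ge0$ on the subsets of $S_0$ such that
\[\nu(S_0)>0,\qquad\ord\E_S\ge\nu(S),\qquad\nu(S\sqcup S')\le\nu(S)+\nu(S')-|\langle\tB S,S'\rangle|.\]
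A {\it symmetry} is a sequence of mutations followed by a renumbering that reproduces $B$ and the $d_k$. It acts on $V$ by (\ref{trop}).

\begin{defn}
Let $B$ be invertible. A frame consists of non-zero lattice points $h_1,\ldots,h_r\in V$ fixed by $\tau$ and symmetries $T_1,\ldots,T_r$. With $\delta_i=f(h_i)$ and $C=\sum_i\N h_i$ we require the following.
\begin{itemize}
\item[(F1)] Each $T_j$ fixes every $h_i$, and $T_j^Ng/N$ tends to a positive multiple of $h_j$ for some $g\in V$.
\item[(F2)] A lattice point with a finite orbit under each $T_j$ lies in $C$.
\item[(F3)] If $\sum_is_i\delta_i\ge0$ in all seeds, then all $s_i\ge0$.
\item[(F4)] For each $i$ there is a seed in which either $\delta_i$ has an odd entry, or $\delta_i=2S_0$ for a set $S_0$ that carries a gauge.
\end{itemize}
\end{defn}

The model is a pants decomposition with its Dehn twists. Since $2h_i=-B\delta_i$, condition (F3) makes the $h_i$ linearly independent. The next lemma explains the purpose of a gauge.

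\begin{lemma}\label{thin}
Let $\tau h=h$ and $f(h)=2S_0$, where $S_0$ carries a gauge. Suppose that for every $n\ge0$ the product $L_hL_{nh}$ is a combination of the $L_{jh}$ with $0\le j\le n+1$. Then $L_{nh}$ does not occur in it.
\end{lemma}
\begin{proof}
We discard every $Y^e$ for which $e$ is not a subset of $S_0$. Since $h=-\tB S_0$, the hypothesis becomes
\begin{equation}\label{alpha}
L_hL_{nh}\equiv L_{(n+1)h}+\alpha_nX^{(n+1)h+\tB S_0},
\end{equation}
and we must show $\alpha_n=0$.

There is a unique factorization $\E\equiv\E_-\E_+$ in which $\E_--1$ is supported on $\langle h,S\rangle<0$ and $\E_+$ on $\langle h,S\rangle\ge0$. The sums $\sum a_SY^S$ with $\ord a_S\ge\nu(S)$ form a graded algebra containing $\E$. Hence it contains $\E_\pm$.

The logarithms $\pm Y^c/(v^d-v^{-d})$ of the factors of $\E$ generate a graded Lie algebra over $\Q$, and the factorization can also be carried out in its group. These generators change sign under the bar involution. Their commutators with monomials have Laurent coefficients, because $d$ divides $\langle m,c\rangle$ for all $m$. So $\lambda=\E_-X^h\E_-^{-1}$ is bar-invariant, with coefficients in $\Q[v^{\pm1}]$. We claim that $L_{nh}\equiv\lambda^n$, which gives $\alpha_n=0$.

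Otherwise let $S$ be a minimal set at which some $L_{nh}-\lambda^n$ has a non-zero coefficient. Call these coefficients $\beta_n$. In $\lambda^n\E\equiv\E_-X^{nh}\E_+$ the coefficient at $S$ is
\[\theta_n=\sum_{S=S'\sqcup S''}v^{n\langle h,S''-S'\rangle+\langle\tB S',S''\rangle}(\E_-)_{S'}(\E_+)_{S''}.\]
Every term has order at least $\nu(S)$. For $n\ge1$ a term can have order zero only if $\nu(S)=0$, $S'=\emptyset$ and $\langle h,S\rangle=0$. Proposition \ref{orth} gives $\beta_n+\theta_n\in\mm$. Since $\beta_n$ is bar-invariant, it is a non-zero constant independent of $n\ge1$, and $\nu(S)=\langle h,S\rangle=0$. In particular $S\ne S_0$. But then (\ref{alpha}) for $n=1$ gives $\beta_2=2\beta_1$, a contradiction.
\end{proof}

\subsection{The recursion}
\begin{theorem}\label{thm:rec}
Let $\A$ be tame, let $J\subseteq I_0$, and let $h_1,\ldots,h_r$ be a frame for $B_J$. Then the lifts $h_i=-\frac12\tB\delta_i$ vanish on $I_0\setminus J$, the elements $\zeta_i=L_{h_i}$ commute, and
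\[L_{m+n_1h_1+\cdots+n_rh_r}=X^m\,S_{n_1}(\zeta_1)\cdots S_{n_r}(\zeta_r)\]
for all $n_i\ge0$ and all cluster monomials $X^m$ in the variables outside $J$.
\end{theorem}
\begin{proof}
For $\bn\in\N^r$ put $L(\bn)=L^J_{\sum n_ih_i}$, and put $L(\bn)=0$ if some $n_i<0$. For the moment let $\zeta_i$ denote $L(\ep_i)$. In the first two steps we mutate only in $J$.

{\it Step 1: coherence.} By (F1), (B1) and Lemma \ref{phi}, the function $\phi_{h_i}$ is invariant under $T_j$. Passing to the limit in (F1) gives $\phi_{h_i}(h_j)=0$. By convexity $\phi_{h_i}$ vanishes on $C$. Hence the $h_i$ are coherent and $\Lambda(h_i,h_j)=0$.

{\it Step 2: products.} Let $L^J_{g'}$ occur in $\zeta_iL(\bn)$. By Lemma \ref{box}(a), in every seed we have
\[g'=h_i+\sum_jn_jh_j+\tB e,\qquad0\le e\le\delta_i+\sum_jn_j\delta_j.\]
So $g'$ has a finite orbit under each $T_j$. By (F2) its part on $J$ is $\sum n_j'h_j$ with $\bn'\in\N^r$. Since $B_J$ is invertible, $e=\frac12\sum s_j\delta_j$ in every seed, where $(s_j)=\bn+\ep_i-\bn'$. Hence $L^J_{g'}=L(\bn')$, and (F3) gives $\bn'\le\bn+\ep_i$. Therefore
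\begin{equation}\label{tri}
\zeta_iL(\bn)\in L(\bn+\ep_i)+\operatorname{span}\{L(\bn')\colon\bn'\le\bn+\ep_i,\ |\bn'|\le|\bn|\}.
\end{equation}
Moreover, $L(n\ep_i)$ does not occur in $\zeta_iL(n\ep_i)$. Indeed, it would require $e=\delta_i/2$, which is excluded by (F4) and Lemma \ref{thin}.

{\it Step 3: unfreezing.} Let $k\in I_0\setminus J$. The column $\beta=(b_{jk})_{j\in J}$ mutates by (\ref{trop}), and it stays bounded because $\A$ is tame. So $\beta\in C$ and $\phi_{h_i}(\beta)=0$. If $X^a$ occurs in $\zeta_i$, then $a\in\tB\Q^J$, so
\[d_ka_k=-\Lambda(\beta,a)\ge0,\]
with equality for $a=\pm h_i$. By (\ref{tri}) each $L(\bn)$ is a polynomial in the $\zeta_i$, so it contains no negative power of $X_k$. It commutes with $X^m$. Lemma \ref{box}(b) now gives $X^mL(\bn)=L_{m+\sum n_ih_i}$. In particular $\zeta_i=L_{h_i}\in\A$ and $D(\zeta_i)=\zeta_i$.

{\it Step 4: three terms.} It remains to show that the elements
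\[x_i(\bn)=\zeta_iL(\bn)-L(\bn+\ep_i)-L(\bn-\ep_i)\qquad(\bn\in\N^r)\]
vanish. Suppose that they vanish for $|\bn|<N$, but not for all $|\bn|=N$. Expand the $x_i(\bn)$ and $\overline{x_i(\bn)}$ with $|\bn|=N$ in the basis, and let $v^\mu$ be the lowest power that appears. Then $\mu\le0$. Proposition \ref{adj} and (\ref{on}) give
\[(x_i(\bn),L(\bn'))\equiv(L(\bn),\overline{x_i(\bn')})\pmod\mm.\]
So for $|\bn|,|\bn'|\le N$, the coefficient of $v^\mu L(\bn')$ in $x_i(\bn)$ equals that of $v^\mu L(\bn)$ in $\overline{x_i(\bn')}$. If it is non-zero, then $|\bn|=|\bn'|=N$. Moreover (\ref{tri}) gives $\bn'\le\bn+\ep_i$ and $\bn\le\bn'+\ep_i$. Hence $\bn'=\bn$.

Thus $v^\mu L(\bn)$ occurs in some $x_i(\bn)$. By the end of Step 2 we have $n_j>0$ for some $j\ne i$. Evaluating $\zeta_iL(\bn-\ep_j)\zeta_j$ in two ways with the induction hypothesis gives
\[x_i(\bn)=\overline{x_j(\bn+\ep_i-\ep_j)}.\]
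We have just seen that $v^\mu L(\bn)$ cannot occur on the right hand side. This is a contradiction.
\end{proof}

\section{The construction of frames}\label{sec:frames}
In this section $B$ stands for any of the matrices $B_J$.

\begin{prop}\label{frames}
If $B$ is tame, then every filling lattice point lies in the monoid $C$ of a frame, and the cluster cones are dense in $V$.
\end{prop}

The density statement is included for the sake of an induction on the rank. Frames for the connected components of $B$ combine to a frame, so we may assume that $B$ is connected. By \cite{FST1,FST2} one of the following holds.
\begin{itemize}
\item $B$ is of finite type.
\item $B$ comes from a triangulated surface or weighted orbifold. We count the two affine types of rank two here, as the annulus and as the monogon with two orbifold points of different weights.
\item $B$ is of exceptional affine or elliptic type.
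\item $B$ is of type $X_6$ or $X_7$.
\end{itemize}
In finite type the cluster cones cover $V$, so no point is filling. Type $X_7$ has no reddening sequence, because each of its quivers has a positive vector $u\in\ker B$ and mutation preserves $\langle g,u\rangle$; see \cite{S}. We treat the other cases in turn.

\subsection{Surfaces and orbifolds}
Rule (\ref{trop}) is the mutation rule for shear coordinates on the orbifold of the transposed matrix. Let $2\eta$ be the value of $d_k$ on ordinary arcs. Call a pending arc and its orbifold point {\it short} if $d_k=\eta$, and {\it long} if $d_k=4\eta$. We use the following facts from \cite[Section 6]{FST2} and \cite{Y}. In rank two they are elementary.

Lattice points correspond to laminations, and disjoint curves are coherent. A curve that joins two orbifold points, necessarily short, counts as half of the closed curve around it. Every other non-closed component of a lamination is a sum of degrees of tagged arcs that are coherent with the lamination. A closed curve is coherent with every arc disjoint from it. Under iteration of Dehn twists along disjoint curves, a lamination eventually moves in an arithmetic progression. The difference is the sum of these curves, weighted by intersection numbers. Finally, a closed orbifold with one puncture has no reddening sequence. In all other cases every tagged arc is a cluster variable and the cluster cones are dense.

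Let $g$ be filling. By Lemma \ref{cone} it consists of closed curves and meets every arc. Given a marked point, consider a loop based there which runs parallel to a nearest curve of $g$. It avoids $g$, so it must be a boundary segment. Hence {\it there are no punctures, and every boundary component has one marked point.}

The map $\tau$ rotates every boundary component to the next marked point, since this rotation takes the laminates with coordinates $\ep_k$ to those with coordinates $-\ep_k$ (compare \cite{BQ}). Here it is the product of the boundary twists, so it fixes closed curves. If $Bu=0$, then $\langle\tau^Ng',u\rangle=(-1)^N\langle g',u\rangle$ for all $g'$. This sequence is eventually arithmetic, so $u=0$. Thus $B$ is invertible.

For a closed curve $c$ we have $Bf(c)=-2c$. This is the usual formula for shear coordinates in terms of intersection numbers. Hence $f_k(c)$ is the number of crossings of $c$ with the arc $k$, doubled if $k$ is short.

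Extend the curves of $g$ to a maximal system $c_1,\ldots,c_r$ of disjoint, non-isotopic, essential closed curves. It includes the curves parallel to the boundary. Let $T_i$ be the Dehn twist along $c_i$. Put $h_i=c_i/2$ if $c_i$ bounds a disc with exactly two orbifold points, both short. Otherwise put $h_i=c_i$. Then $g\in C$ and (F1) holds. A lamination with finite orbits is disjoint from all $c_i$, which gives (F2).

If $c_i$ is parallel to the boundary, some arc crosses $c_i$ and no other $c_j$. Otherwise some closed curve has this property. Twisting an arc along it makes the intersection number with $c_i$ large and leaves the others unchanged. This gives (F3).

We check (F4). Suppose that $c_i$ does not separate, or has marked points on both sides, or cuts off a long point from the marked points, or equals $2h_i$. Then a suitable arc crossing $c_i$ once gives an entry $1$ of $\delta_i$.

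In the remaining case, a loop at a marked point parallel to $c_i$ cuts off an orbifold $\Sigma$ with one boundary segment and only short orbifold points. Triangulate $\Sigma$ and let $S_0$ be the set of its interior arcs. Then $\delta_i=2S_0$. We regard a pending arc as a side of a single triangle. There are at least two triangles in $\Sigma$, because $c_i\ne2h_i$. Put
\[\nu(S)=\eta\cdot\#\{\text{triangles with an odd number of sides in }S\}.\]
Then $\nu(S_0)>0$. A triangle contributes to $\langle\tB S,S'\rangle$ only if it has exactly one side in each of the disjoint sets $S,S'$. It then contributes $\pm2\eta$. This proves the third condition for a gauge.

For the second condition we use Lemma \ref{box}(c) and the product formula for $\E^{S_0}$. It suffices to show the following for every triangulation of $\Sigma$. Its triangles can be matched with the initial ones so that the triangles containing an arc $k$ correspond to the initial triangles on whose sides the $c$-vector of $k$ has odd sum. Indeed, this gives $\nu(c)=d$ for each factor $\Psi_d(Y^c)^{\pm1}$ in which $c$ is a subset.

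The assertion follows by induction on flips. A flip of a short arc changes no $c$-vector modulo $2$. A flip of an ordinary arc adds its $c$-vector to those of two opposite sides of its quadrilateral. These two sides thereby exchange their triangles, as required. So $\nu$ is a gauge.

\subsection{Affine and elliptic types}
\begin{lemma}\label{open}
Assume Proposition \ref{frames} in smaller rank. Let $\phi$ be a continuous map from $V$ to a normed space. Suppose that $\phi$ is linear on cluster cones, and non-zero and bounded on the degrees of cluster variables. If $\{\phi\ne0\}$ is connected, then it is covered by the $Z_\gamma$ and lies in the closure of the union of the cluster cones.
\end{lemma}
\begin{proof}
Let $U$ be the union of the interiors of the $Z_\gamma$. By Lemma \ref{cone}, every $\theta\in\overline U$ is a limit of sums $\theta_j=\sum_ia_{ji}g_{ji}$, where $a_{ji}\ge0$ and the $g_{ji}$ are the degrees of a cluster. By coherence the summands $a_{ji}g_{ji}$ are bounded. If $\phi(\theta)\ne0$, then not all $a_{ji}$ tend to zero. Along a subsequence, a fixed variable $\gamma=X_k$ then occurs with coefficient at least some $a>0$. So $\theta\in Z_\gamma+a\ep_k\subseteq U$. Thus $U\cap\{\phi\neq0\}$ is non-empty, open and closed in $\{\phi\ne0\}$.
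\end{proof}

Let $B$ be of exceptional affine or elliptic type. We show that no lattice point is filling. By \cite[Section 6]{FST1}, the matrix $-B^T$ has a skew-symmetric unfolding $\widehat B$. Its type is affine, or one of $D_4^{(1,1)},E_6^{(1,1)},E_7^{(1,1)},E_8^{(1,1)}$. Put $\kappa=1$ in the affine case and $\kappa=2$ otherwise. Then $\dim V\ge\kappa+2$.

The space $V$ consists of the blockwise constant vectors in the space $\widehat V$ of $\widehat B$, and its mutations are restrictions of composite mutations. A reddening sequence lifts to a reddening sequence, since it takes $(-1,\ldots,-1)$ to $(1,\ldots,1)$. So $\tau$ is the restriction of $\widehat\tau$.

The matrix $\widehat B$ is categorified by the cluster category of $\cH=\operatorname{coh}\mathbb X$, where $\mathbb X$ is a domestic or tubular weighted projective line (\cite{BKL,BG}). Cluster variables correspond to exceptional sheaves, degrees to indices, and $\widehat\tau$ to the Auslander-Reiten translation $\tau_\cH$. By \cite{P,DF}, every lattice point is the index of a generic object, independently of the seed. A direct sum is generic if and only if its summands are generic and have no extensions with each other. Their indices are then coherent. In our case a generic object is therefore the sum of a rigid object and of general quasi-simple sheaves $M$ from homogeneous tubes. If such an $M$ occurs, then all summands have the slope of $M$.

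{\it The fixed set of $\widehat\tau$ has dimension at most $\kappa$.} An exceptional sheaf has an extension with its translate. So a fixed lattice point is a multiple of the index $h$ of some $M$. We have $2h=-\widehat B\delta$ with $\delta_k=|\chi_\cH(E_k,M)|$, where $\bigoplus E_k$ is the initial cluster-tilting object and $\chi_\cH$ is the Euler form. The class of $M$ lies in the radical of the associated quadratic form, which has rank $\kappa$. The fixed set is rational polyhedral, so the claim follows.

{\it The map $1-\widehat\tau$ is bounded on the indices of exceptional sheaves $E$.} The $k$-th coordinate of the index is the difference of the multiplicities of $E_k$ in the two terms of a minimal presentation. Each multiplicity is the dimension of a cokernel in a long exact Hom sequence of an exchange triangle of $E_k$. The connecting morphism of that triangle spans a one-dimensional space, so the triangle lifts to $D^b(\cH)$. There the long exact sequences are bounded. Hence the index is a fixed linear combination of the numbers $\dim\operatorname{Hom}_\cH(G,E)$ and $\dim\operatorname{Ext}^1_\cH(G,E)$, for finitely many exceptional sheaves $G$.

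Apart from the finitely many $E$ that share a tube with some $G$, these numbers are $[\pm\chi_\cH(G,E)]_+$. The classes $[E]-[\tau_\cH E]$ form a finite set, because there are finitely many roots modulo the radical and $\tau_\cH$ fixes the radical. This proves the claim.

The degree of a cluster variable of $B$ is a sum of indices from one cluster of $\widehat B$. So Lemma \ref{open} applies to $\phi=1-\tau$, whose zero set has codimension at least two. The cluster cones are therefore dense, and a filling lattice point $g$ must be a positive multiple of some $h$.

Let $p_i$ be the ranks of the exceptional tubes with the slope of $M$. The rigid objects of such a tube form a simplicial sphere of dimension $p_i-2$ (\cite{BMV}), and $\sum(p_i-1)=\dim\widehat V-2$. Consider the vectors $ah+g''$, where $a>0$ and $g''$ lies in the cone of a rigid object of this slope. They form an injective continuous image of $\R_{>0}\times\R^{\dim\widehat V-2}$. They lie in the hyperplane $\delta^\perp$, since all summands have no extensions with a general $M$. By invariance of domain they form a neighbourhood of $g$ in $\delta^\perp$.

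Since $\dim(V\cap\delta^\perp)>\kappa$, this neighbourhood contains a point $ah+g''\in V$ not fixed by $\tau$. That point lies in some $Z_\gamma$. By coherence $f(ah+g'')=af(h)+f(g'')$ in every seed, so $g\in Z_\gamma$ too. Thus no lattice point is filling.

\subsection{The type $X_6$}
We write $b_{ij}$ for the signed number of arrows $i\to j$ and rescale so that $d_k=1$. The mutation class consists of five quivers (\cite{DO}). One is the {\it hexagon} $H$, with vertex set $\Z/6$ and arrows $i\to i\pm1$ and $i+3\to i$ for even $i$. Its matrix is invertible. The others are $\mu_3H$, the quiver
\[H'=\mu_0\mu_3H\colon\qquad0\to2\rightrightarrows1\to0,\qquad0\to4\rightrightarrows5\to0,\qquad3\to0,\]
and the opposites of these two.

Let $u$ have the entry $2$ at the vertex $0$ of $H'$ and of its opposite, and the entry $1$ at every other vertex of the five quivers. Inspection shows that every mutation satisfies
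\[u_k+u_k'=\max\Bigl(\sum_{j\to k}u_j,\ \sum_{k\to j}u_j\Bigr).\]
Hence the vectors $h_0=-Bu$ obey (\ref{trop}). So $h_0$ is fixed by every symmetry, including $\tau$, and $\delta_0=2u$. In $H$ we have $h_0=(-1,1,-1,1,-1,1)$.

On the cluster cone of any seed, $\phi_{h_0}(g)=\langle g,u\rangle$. By Lemma \ref{phi} the zero set of $\phi_{h_0}$ lies in the hyperplane $u^\perp$ and misses its point $-h_0$. So Lemma \ref{open} applies. The cluster cones are dense, and a filling $g$ has $\phi_{h_0}(g)=0$. In every hexagon such a $g$ has coordinate sum $0$ and, weakly, the signs of $h_0$.

Put $x_i=g_i+g_{i+1}$. The two triples $(x_2,x_0,x_4)$ and $(x_3,x_5,x_1)$ have sum $0$, and they determine $g$ modulo $h_0$. In $H'$ the coordinates of $g$ at $2,1,4,5$ are $x_2,x_0,x_3,x_5$. Let $T_1$ be the symmetry that mutates $H'$ at $2$ and exchanges $1$ and $2$. Define $T_2$ in the same way with $4$ and $5$. Then $T_i$ fixes the other triple and acts on the $i$-th by
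\[(x,y,z)\mapsto(y-2[-x]_+,\ -x,\ z+2[x]_+).\]
This is the action of a Dehn twist on the closed laminations of the once-punctured torus. Its conjugates under the rotations of $H$ generate the action of the mapping class group, which is transitive on simple closed curves. So we may assume that the triples are $(-k_i,k_i,0)$ with $k_i\ge0$. Then
\[g=k_0h_0+k_1h_1+k_2h_2,\qquad h_1=\ep_1-\ep_2,\quad h_2=\ep_5-\ep_4,\quad k_0=g_3\ge0.\]

We check that $h_0,h_1,h_2$ form a frame. In $H'$, the element $L_{h_1}^{\{1,2\}}$ is the Kronecker element of \cite{La}, with terms at $e=0,\ep_2,\ep_1+\ep_2$. By Lemma \ref{box}(b) it equals $L_{h_1}$. So $\delta_1=\ep_1+\ep_2$ and $\tau h_1=h_1$. The same holds for $h_2$.

Let $\sigma$ be the symmetry that mutates $H$ at $0,2,4$ and renumbers $i$ as $i-1$. Put $T_0=\sigma^3$. For any vector $g$, the map $\sigma$ lowers the coordinate sum $l(g)$ by $[g_0]_++[g_2]_++[g_4]_+$. If the mutated coordinates are non-positive, then $\sigma$ fixes the first triple, rotates the second, and raises $g_0+g_2+g_4$ by $l(g)$. As long as this is the case,
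\[T_0g=g-l(g)h_0.\]
Together with the formula for $T_1$ and $T_2$, this gives (F1). It also shows that a vector with a finite $T_0$-orbit has $l(g)=0$ and the signs of $h_0$. Finite orbits under $T_1$ and $T_2$ then force the triples to be $(-k_i,k_i,0)$ with $k_i\ge0$. This is (F2).

At the vertex $3$ of $H'$ only $\delta_0$ is non-zero. A rotated copy of $T_1$ fixes $h_0$ and $h_2$ and moves $h_1$ to infinity, and similarly for $T_2$. This gives (F3).

For (F4) only $\delta_0$ needs attention. In $H$ it equals $2I_0$. Let $\nu(S)$ be $|S|$ plus the minimum of $\sum_{i\prec j}b_{ij}$ over the linear orders $\prec$ on $S$. Concatenating orders gives the third condition for a gauge. The values are as follows:
\begin{itemize}
\item $\nu(S)=|S|$ if $S$ spans no arrow;
\item $\nu(S)=2$ for an oriented square and $\nu(S)=0$ for any other square;
\item $\nu(S)=1$ in all remaining cases, including $S=I_0$.
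\end{itemize}
We have $\ord\E_S\ge1$ for $S\ne\emptyset$ by Proposition \ref{orth}. In the first case $\ord\E_S=|S|$ by Lemma \ref{box}(c). Finally, $\sum_ie_i+\sum_{i\to j}e_ie_j$ is odd on every $c$-vector, by induction on mutations. So all exponents of $v$ in $\E_S$ have the parity of this function at $e=S$. For a square this gives $\ord\E_S\ge2$. Thus $\nu$ is a gauge, and Proposition \ref{frames} is proved. \qed

\section{The dichotomy between tame and wild type}
\subsection{The basis in tame type}
\begin{theorem}\label{thm:tame}
Let $\A$ be tame and let $L_g$ be a basis element. In a suitable seed there are a cluster monomial $X^m$ and basis elements $\zeta_i=L_{h_i}$, $1\le i\le r$, all commuting with each other, such that $g=m+\sum k_ih_i$ with $k_i\in\N$ and
\[L_{nm+n_1h_1+\cdots+n_rh_r}=X^{nm}\,S_{n_1}(\zeta_1)\cdots S_{n_r}(\zeta_r)\]
for all $n,n_1,\ldots,n_r\in\N$. The degrees $h_i$ are linearly independent.
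\end{theorem}
\begin{proof}
Choose a seed in which the support $J$ of $f(g)$ is as small as possible. Then $L_g=L_g^J$, and $g_k\ge0$ for $k\in I_0\setminus J$. The restriction of $g$ to $J$ is filling for $B_J$. Otherwise mutations in $J$ would produce one more cluster variable that quasi-commutes with $L_g$. Now apply Proposition \ref{frames} to $B_J$, and then Theorem \ref{thm:rec}. If $J$ is empty, take $r=0$.
\end{proof}

\subsection{The absence of recursions in wild type}
Suppose that $\A$ is not tame. Choose a seed with $|b_{12}b_{21}|>4$ and $\omega=d_2b_{21}>0$, and freeze all indices except $1$ and $2$. Put
\[\chi(e,e')=d_1e_1e_1'+d_2e_2e_2'-\omega e_1e_2',\qquad Q_g(e)=\langle g,e\rangle+\chi(e,e).\]
Since $\omega^2>4d_1d_2$, there is a $\beta\in\N^2$ with $\chi(\beta,\beta)<0$. Choose a degree $g^*$ such that $\langle g^*,e\rangle$ is a positive multiple of $\beta_2e_1-\beta_1e_2$.

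The next lemma is a local form of the description of supports conjectured by Lee-Li-Rupel-Zelevinsky (\cite{LLRZ}). Li (\cite{Li}) proved that description for skew-symmetric matrices.

\begin{lemma}\label{supp}
There is an $\epsilon>0$ such that the following holds for $e\in\N^2$ with $|e|\le\epsilon n$. If $Q_{ng^*}(e)>0$, then $c_{ng^*,e}=0$. If $Q_{ng^*}(e)=0$, then $c_{ng^*,e}=1$.
\end{lemma}
\begin{proof}
Here $\E=\Psi_{d_1}(Y^{\ep_1})\Psi_{d_2}(Y^{\ep_2})$. By Euler's identity, the coefficient of $X^{g+\tB e}$ in $X^g\E^{-1}$ lies in $v^{Q_g(e)}(1+\mm)$. Inverting Proposition \ref{orth} gives
\[X^g\E^{-1}=L_g+\sum_{e\ne0}p_{g,e}L_{g+\tB e},\qquad p_{g,e}\in\mm.\]
So for $e\ne0$ we have
\begin{equation}\label{KL}
c_{g,e}+p_{g,e}+\sum_{\substack{e'+e''=e\\ e',e''\ne0}}p_{g,e'}\,c_{g+\tB e',e''}\in v^{Q_g(e)}(1+\mm).
\end{equation}
A direct calculation gives
\[Q_g(e')+Q_{g+\tB e'}(e'')=Q_g(e)-2\chi(e',e'').\]

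The form $\chi$ is negative on the four pairs in $\{\ep_1,\beta\}\times\{\beta,\ep_2\}$. By compactness there is a $\rho>0$ such that $\chi(e',e'')<0$ for all non-zero $e',e''\ge0$ with
\[\langle g^*,e'\rangle\ge-\rho|e'|,\qquad\langle g^*,e''\rangle\le\rho|e''|.\]
Take $\epsilon$ small compared with $\rho$. Consider $g=ng^*+\tB e^0$ with $e^0\ge0$ and $|e^0|+|e|\le\epsilon n$. We prove by induction on $|e|$ that
\[c_{g,e}+p_{g,e}\in v^{Q_g(e)}(1+\mm)\qquad(e\ne0).\]
Since $c_{g,e}$ is bar-invariant, this implies the lemma. It also implies that both summands have order at least $Q_g(e)$, and that $c_{g,e}=0$ whenever $Q_g(e)>0$.

Consider a non-zero term of the sum in (\ref{KL}). By induction $Q_{g+\tB e'}(e'')\le0$. For small $\epsilon$ this forces $\langle g^*,e''\rangle\le\rho|e''|$. If $\langle g^*,e'\rangle\ge-\rho|e'|$, then the term has order at least $Q_g(e)-2\chi(e',e'')>Q_g(e)$. Otherwise, for small $\epsilon$,
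\[-Q_g(e')\ge\tfrac12\rho n|e'|\ge2\chi(e',e'').\]
Since $p_{g,e'}\in\mm$, the order then exceeds $Q_{g+\tB e'}(e'')\ge Q_g(e)$. In both cases the term lies in $v^{Q_g(e)}\mm$, which completes the induction.
\end{proof}

\begin{theorem}\label{thm:wild}
Let $\A$ be not tame. At $v=1$, the basis elements $L_{ng^*}$ of $\A$ satisfy no relation $\sum_{j=0}^pa_j(n)L_{(n-j)g^*}=0$ for all large $n$, with polynomials $a_j\in\Q(X_i\colon i\in I)[n]$ that are not all zero.
\end{theorem}
\begin{proof}
Suppose that there is such a relation. Clear denominators, divide by $X^{ng^*}$, and keep the monomials in one coset of $\tB\Z^{I_0}$ that meets the coefficients. Among the monomials of the resulting coefficients, keep those whose exponents in the $Y^{\ep_k}$ with $k\ne1,2$ are lexicographically minimal. By (B4) we obtain a non-trivial relation in rank two. With $c(n,e)=c_{ng^*,e}|_{v=1}$ it reads
\begin{equation}\label{rec}
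\sum_{s\in S}r_s(n)\,c\bigl((n,e)-s\bigr)=0\qquad(n\gg0,\ e\in\Z^2).
\end{equation}
Here $S\subseteq\Z^3$ is finite and non-empty, and the $r_s$ are non-zero polynomials.

The ternary quadratic form $Q(n,e)=n\langle g^*,e\rangle+\chi(e,e)$ is non-degenerate, since $\chi(\beta,\beta)\ne0$. Its zero cone contains infinitely many rational rays with $e_1,e_2>0$ and $|e|<\epsilon n$. To find them, take $e$ close to $\beta$ with $\langle g^*,e\rangle>0$ and solve for $n$. For $s\ne s'$, the differential of $Q$ vanishes on $s-s'$ along at most two of these rays. So one ray contains a lattice point $P$ at which $dQ_P$ is injective on $S$.

Let $s_0\in S$ maximize $dQ_P$. Evaluate (\ref{rec}) at $(n,e)=NP+s_0$ with $N$ large. For $s\ne s_0$ we have
\[Q(NP+s_0-s)=N\,dQ_P(s_0-s)+O(1)>0.\]
By Lemma \ref{supp} the relation reduces to $r_{s_0}(n)=0$. This holds for infinitely many $n$, a contradiction.
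\end{proof}

\subsection{Conclusion}
Recall that $S_aS_b=S_{a+b}+S_{a+b-2}+\cdots+S_{|a-b|}$. So Theorem \ref{thm:tame} also gives the expansion of every product of two basis elements from one of its families, in particular from one ray. This extends Lampe's formula for $B[n,0,0,n]B[1,0,0,1]$. For instance, $L_g^2$ is a sum of exactly $\prod_i(k_i+1)$ distinct basis elements.

\begin{cor}
In tame type, the square of a basis element is a basis element if and only if it is a cluster monomial.
\end{cor}

The tame case includes $w=c^2$ for a Coxeter element $c$ of any affine type, twisted or untwisted. It also includes the longest element in types $A_5$ and $D_4$, whose cluster types are $E_8^{(1,1)}$ and $E_6^{(1,1)}$ (\cite{GLS1}), and in their foldings $B_3$, $C_3$ and $G_2$ (\cite{De}). Thus Theorem \ref{thm:tame} applies to the whole dual canonical basis of $U_q(\mathfrak n)$ in the five types of \cite{Le}.

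We end with the main theorem.

\begin{theorem}\label{thm:main}
Let $\mathfrak g$ be a symmetrizable Kac-Moody algebra and let $w$ be an element of its Weyl group. The following statements are equivalent.
\begin{itemize}
\item[(a)] The quantum cluster algebra $U_q^+(w)$ is tame.
\item[(b)] Up to a power of $q$, every dual canonical basis element is a product $X^mS_{k_1}(\zeta_1)\cdots S_{k_r}(\zeta_r)$ with the properties stated in Theorem \ref{thm:tame}.
\item[(c)] For every $\mathbf a$, the series $\sum_{n\ge0}B[n\mathbf a]\,t^n$ is a rational function of $t$ at $q=1$.
\item[(d)] For every $\mathbf a$, the sequence $B[n\mathbf a]$ satisfies at $q=1$ a non-trivial linear recursion whose coefficients are polynomials in $n$ over the field of fractions.
\end{itemize}
The same equivalence holds, with $L_{ng}$ in place of $B[n\mathbf a]$, for every quantum cluster algebra $\A$ as in Subsection \ref{setup}.
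\end{theorem}
\begin{proof}
Theorem \ref{thm:tame} shows that (a) implies (b). Under (b) we have $L_{ng}=X^{nm}\prod_iS_{nk_i}(\zeta_i)$. At $v=1$ each factor satisfies a linear recursion in $n$ with constant coefficients, hence so does the product. This gives (c), and (c) implies (d). Theorem \ref{thm:wild} shows that (d) implies (a).

To pass between $L_{ng}$ and $B[n\mathbf a]$, note that (\ref{trop}) preserves rays, that the initial degree is linear in $\mathbf a$, and that a frozen factor only rescales $t$.
\end{proof}

\begin{thebibliography}{KKKO}
\bibitem[AG]{AG} F. Ambrosino, D. Gaiotto, \emph{Renormalization group flow in Schur quantization}, arXiv:2503.16685.
\bibitem[ALS]{ALS} N. Arkani-Hamed, T. Lam, M. Spradlin, \emph{Non-perturbative geometries for planar $\mathcal N=4$ SYM amplitudes}, arXiv:1912.08222.
\bibitem[BG]{BG} M. Barot, C. Gei\ss, \emph{Tubular cluster algebras}, Math. Z. {\bf 271} (2012).
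\bibitem[BKL]{BKL} M. Barot, D. Kussin, H. Lenzing, \emph{The cluster category of a canonical algebra}, Trans. Amer. Math. Soc. {\bf 362} (2010).
\bibitem[BZ1]{BZ1} A. Berenstein, A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. {\bf 195} (2005).
\bibitem[BZ2]{BZ2} A. Berenstein, A. Zelevinsky, \emph{Triangular bases in quantum cluster algebras}, arXiv:1206.3586.
\bibitem[BQ]{BQ} T. Br\"ustle, Y. Qiu, \emph{Tagged mapping class groups: Auslander-Reiten translation}, Math. Z. {\bf 279} (2015).
\bibitem[BMV]{BMV} A. Buan, R. Marsh, D. Vatne, \emph{Cluster structures from 2-Calabi-Yau categories with loops}, Math. Z. {\bf 265} (2010).
\bibitem[C]{C} P. Cao, \emph{$F$-invariant in cluster algebras}, arXiv:2306.11438.
\bibitem[CGS]{CGS} C. C\'ordova, D. Gaiotto, S.-H. Shao, \emph{Infrared computations of defect Schur indices}, arXiv:1606.08429.
\bibitem[De]{De} L. Demonet, \emph{Categorification of skew-symmetrizable cluster algebras}, Algebr. Represent. Theory {\bf 14} (2011).
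\bibitem[DF]{DF} H. Derksen, J. Fei, \emph{General presentations of algebras}, Adv. Math. {\bf 278} (2015).
\bibitem[DO]{DO} H. Derksen, T. Owen, \emph{New graphs of finite mutation type}, Electron. J. Combin. {\bf 15} (2008).
\bibitem[FST1]{FST1} A. Felikson, M. Shapiro, P. Tumarkin, \emph{Cluster algebras of finite mutation type via unfoldings}, arXiv:1006.4276.
\bibitem[FST2]{FST2} A. Felikson, M. Shapiro, P. Tumarkin, \emph{Cluster algebras and triangulated orbifolds}, arXiv:1111.3449.
\bibitem[GLS1]{GLS1} C. Gei\ss, B. Leclerc, J. Schr\"oer, \emph{Semicanonical bases and preprojective algebras}, Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005).
\bibitem[GLS2]{GLS2} C. Gei\ss, B. Leclerc, J. Schr\"oer, \emph{Cluster structures on quantum coordinate rings}, Selecta Math. {\bf 19} (2013).
\bibitem[GY]{GY} K. Goodearl, M. Yakimov, \emph{Integral quantum cluster structures}, Duke Math. J. {\bf 170} (2021).
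\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018).
\bibitem[K]{K} B. Keller, \emph{Cluster algebras and derived categories}, arXiv:1202.4161.
\bibitem[La]{La} P. Lampe, \emph{A quantum cluster algebra of Kronecker type and the dual canonical basis}, arXiv:1002.2762.
\bibitem[Le]{Le} B. Leclerc, \emph{Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups {\bf 8} (2003).
\bibitem[LLRZ]{LLRZ} K. Lee, L. Li, D. Rupel, A. Zelevinsky, \emph{Greedy bases in rank 2 quantum cluster algebras}, Proc. Natl. Acad. Sci. USA {\bf 111} (2014).
\bibitem[Li]{Li} L. Li, \emph{Nakajima's quiver varieties and triangular bases of rank-2 cluster algebras}, J. Algebra {\bf 634} (2023).
\bibitem[MQ]{MQ} T. Mandel, F. Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.
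\bibitem[P]{P} P.-G. Plamondon, \emph{Generic bases for cluster algebras from the cluster category}, Int. Math. Res. Not. (2013).
\bibitem[Q1]{Q1} F. Qin, \emph{Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. {\bf 166} (2017).
\bibitem[Q2]{Q2} F. Qin, \emph{Dual canonical bases and quantum cluster algebras}, arXiv:2003.13674.
\bibitem[Q3]{Q3} F. Qin, \emph{An analog of Leclerc's conjecture for bases of quantum cluster algebras}, arXiv:2004.12466.
\bibitem[Q4]{Q4} F. Qin, \emph{Analogs of the dual canonical bases for cluster algebras from Lie theory}, arXiv:2407.02480.
\bibitem[QS]{QS} F. Qin, C. Shen, \emph{Band bases as common triangular bases in cluster algebras from surfaces}, arXiv:2606.02164.
\bibitem[S]{S} A. Seven, \emph{Maximal green sequences of exceptional finite mutation type quivers}, SIGMA {\bf 10} (2014).
\bibitem[Y]{Y} T. Yurikusa, \emph{Denseness of $g$-vector cones from weighted orbifolds}, arXiv:2307.02282.
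\end{thebibliography}
\end{document}
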